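\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\newcommand{\N}{{\mathbb N}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\MM}{{\mathcal M}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\paa}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\www}{\widetilde}
\DeclareMathOperator{\inn}{in}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Jac}{Jac}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{conjecture}[lemma]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{notations}[lemma]{Notations}
\newtheorem{remarks}[lemma]{Remarks}
\newtheorem{example}[lemma]{Example}
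\numberwithin{equation}{section}

\begin{document}

\title[Metric Zariski conjecture and quasihomogeneous singularities]
{The metric Zariski multiplicity conjecture for isolated
quasihomogeneous singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The metric Zariski conjecture predicts that ambient bi-Lipschitz
homeomorphisms preserve the multiplicity of complex hypersurface
germs. We prove it in all dimensions when one of the two germs is an
isolated quasihomogeneous singularity. The other germ is arbitrary.
The proof compares the two germs on a whole range of scales. Its main
tool is homology with coefficients in a non-unitary local system.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction and main result}\label{c1}

\noindent
The multiplicity of a hypersurface germ can be read off at once from
an equation. Recovering it from the geometry of the zero set is much
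harder. Zariski asked whether the embedded topological type suffices
\cite{Za71}. Counterexamples were announced recently
\cite{OA26-1}\cite{OA26-2}, and those in \cite{OA26-1} are isolated
quasihomogeneous singularities.

This paper shows that for isolated quasihomogeneous singularities the
answer becomes positive as soon as the homeomorphism is bi-Lipschitz.
After a definition we state the conjecture in question and our result.
Then we compare it with earlier work and describe the proof.

\begin{definition}\label{t1.1}
Let $f,g:(\C^n,0)\to(\C,0)$ be nonzero holomorphic germs, $n\geq 2$.

\medskip
(a) $V(f)$ is the zero set of $f$. The homogeneous part of lowest
degree of $f$ is the {\it initial form} $\inn(f)$. Its degree is the
{\it multiplicity} $m(f)$.

\medskip
(b) $f$ and $g$ have the same {\it ambient bi-Lipschitz type} if a germ
of a bi-Lipschitz homeomorphism $\varphi:(\C^n,0)\to(\C^n,0)$ with
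$\varphi(V(f))=V(g)$ exists.

\medskip
(c) $f$ is an {\it isolated quasihomogeneous singularity} if it has an
isolated critical point at $0$ and if all its monomials have weighted
degree $1$ for some positive rational weights $w_1,\dots,w_n$.
\end{definition}

In (b), the map $\varphi$ need not be subanalytic, and no relation
between the values of $f$ and $g\circ\varphi$ is required.

\begin{conjecture}\label{t1.2}
(Metric Zariski multiplicity conjecture, see
\cite[Conjecture 1]{Sam26})
Reduced germs with the same ambient bi-Lipschitz type have the same
multiplicity.
\end{conjecture}

We do not decide this conjecture for all germs. We prove it for the
isolated quasihomogeneous singularities, with no restriction on the
dimension, the weights or the second germ.

\begin{theorem}\label{t1.3}
Let $f$ be an isolated quasihomogeneous singularity, and let $g$ be any
reduced germ with the same ambient bi-Lipschitz type. Then $m(g)=m(f)$.
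\end{theorem}

By a theorem of K. Saito \cite{Sai71}, this covers every isolated
singularity $f$ which lies in its own Jacobian ideal.

Conjecture \ref{t1.2} was known for $n=2$ \cite{Za32}, for $n=3$
\cite{FS16}, and for multiplicity two \cite{FJS25}. Sampaio
\cite{Sam26} proved it if all components of the tangent cone have
singular loci of dimension at most $2$, and thus for $n=4$. Fernandes,
Medeiros and Sampaio \cite{FMS26} treat the case where {\it both} germs
are Brieskorn-Pham polynomials. There they recover all exponents, and
they do not need the homeomorphism to be ambient. Example \ref{t9.1}
gives quasihomogeneous singularities to which none of these results
applies.

The inequality $m(g)\geq m(f)$ is proved in section \ref{c3}. It uses
limits of rescaled maps as in \cite{Sam16} and the argument with
Lefschetz numbers from \cite{FS16}. The same section shows that
$m(g)>m(f)$ would force $g\circ\varphi$ to be much smaller than $f$ on
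a certain thin region (Proposition \ref{t3.4}).

The opposite inequality takes the rest of the paper. Section \ref{c5}
bounds the gradient of $g$ from below. This builds on Teissier's polar
invariants \cite{Te73}\cite{Te77} and on a twisted form of A'Campo's
formula, which is given in section \ref{c4}. The bound implies that the
set where $g$ is so small contributes no twisted homology on the scale
of the distance to the origin.

The thin region does carry twisted homology, but at first we see it
only on a finer scale. The sections \ref{c6} and \ref{c7} provide the
means to pass from one scale to the next, one variable at a time.
Section \ref{c8} derives the contradiction. Homology of small balls on
several scales is also the main tool in \cite{FMS26}, there with
constant coefficients and for the zero sets themselves. Section
\ref{c9} discusses the scope of the result.

\section{Notations and first reductions}\label{c2}

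\noindent
Because of \cite{Za32} we suppose $n\geq 3$. For semialgebraic choice
and Hardt's triviality theorem we refer to \cite{BCR98}.

\begin{notations}\label{t2.1}
Except in section \ref{c5}, $f$ is an isolated quasihomogeneous
singularity, and $X:=V(f)\subset\C^n$. After a coordinate change, its
weights satisfy $w_1\leq\dots\leq w_n\leq\frac12$ \cite{Sai71}. Put
$\beta_i:=w_i/w_1$ and $D:=1/w_1$, so that
$$1=\beta_1\leq\dots\leq\beta_n\leq D/2.$$
Division with remainder defines $a$ and $e$:
\begin{equation}\label{2.1}
D=a\beta_n+e,\qquad a\in\Z_{\geq 2},\quad 0\leq e<\beta_n.
\end{equation}
The Euclidean norm is $|x|$. We also use
$$\|x\|:=\max_i|x_i|^{1/\beta_i},\qquad
r*x:=(r^{\beta_1}x_1,\dots,r^{\beta_n}x_n)\quad\textup{for }r>0.$$
Then $f(r*x)=r^Df(x)$. As $0$ is the only critical point of $f$, there
is a constant $\kappa>0$ with
\begin{equation}\label{2.2}
\max_i\ \|x\|^{\beta_i}|\paa_if(x)|\geq\kappa\|x\|^D
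\qquad\textup{for all }x\in\C^n.
\end{equation}
\end{notations}

Limits of reduced polynomials need not be reduced. The following
relation keeps track of the multiplicities of their factors.

\begin{definition}\label{t2.2}
For nonzero germs $P,Q:(\C^n,0)\to(\C,0)$ write $P\sim Q$ if there is a
bi-Lipschitz germ $\psi:(\C^n,0)\to(\C^n,0)$ with $\psi(V(P))=V(Q)$
such that $(Q\circ\psi)/P$ has a continuous logarithm on the complement
of $V(P)$ near $0$. This is an equivalence relation.
\end{definition}

\begin{lemma}\label{t2.3}
In Theorem \ref{t1.3} we can suppose that $g$ is a polynomial with an
isolated critical point at $0$ and that $\varphi$ gives $f\sim g$.
\end{lemma}

{\bf Proof:}
An ambient homeomorphism of reduced hypersurfaces preserves the
singular points \cite{AC73}\cite{Le73}. So $g$ has an isolated critical
point, and by finite determinacy it is a polynomial in suitable
coordinates. The Milnor fibers are simply connected \cite{Mi68}.
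Therefore the winding numbers of $f$ and $g$ identify the first
homology groups of the two local complements with $\Z$, and $\varphi$
induces $\pm1$. In the case $-1$ we compose $\varphi$ with complex
conjugation and conjugate the coefficients of $g$. \hfill$\Box$

\medskip
From now on $g$ and $\varphi$ are as in Lemma \ref{t2.3}. The next
lemma is the rescaling construction of \cite{Sam16}, with moving
centers.

\begin{lemma}\label{t2.4}
Let $P$ and $Q$ be polynomials with $P\sim Q$ via $\psi$. Consider
sequences $x_\nu\to0$ in $\C^n$ and $\rho_\nu\to0$ in $\R_{>0}$. For a
subsequence the following holds.

\medskip
(a) The maps
$z\mapsto\rho_\nu^{-1}(\psi(x_\nu+\rho_\nu z)-\psi(x_\nu))$ converge
locally uniformly to a bi-Lipschitz homeomorphism $\psi_\infty$ of
$\C^n$. Suitable scalar multiples of $P(x_\nu+\rho_\nu z)$ and
$Q(\psi(x_\nu)+\rho_\nu z)$ converge to nonzero polynomials $P_\infty$
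and $Q_\infty$.

\medskip
(b) $\psi_\infty(V(P_\infty))=V(Q_\infty)$, and
$(Q_\infty\circ\psi_\infty)/P_\infty$ has a continuous logarithm on all
of $\C^n-V(P_\infty)$. The choice $x_\nu=0$ gives
$\inn(P)\sim\inn(Q)$.
\end{lemma}

{\bf Proof:}
(a) Apply the Arzel\`a-Ascoli theorem to the maps and their inverses.
The polynomials have bounded degrees.

(b) The zero sets converge by Hurwitz's theorem. Along a fixed loop in
$\C^n-V(P_\infty)$, the approximating quotients converge uniformly and
have winding number $0$. \hfill$\Box$

\section{Limit cones and the inequality $m(g)\geq m(f)$}\label{c3}

\noindent
Let $y$ be the tuple of the variables $x_i$ with $\beta_i=\beta_n$, and
let $l\geq1$ be their number. A form $F(y)$ of degree $a$ is called
{\it nondegenerate} if $0$ is its only critical point in $\C^l$. We
consider it also as a polynomial on $\C^n$. Put
$$k_0:=|\{i\,|\,\beta_i=1\}|,\qquad k_1:=|\{i\,|\,\beta_i\leq e\}|.$$

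\begin{lemma}\label{t3.1}
(a) If $e=0$, then $m(f)=a$, and $\inn(f)$ is a nondegenerate form.

\medskip
(b) If $e>0$, then $e$ is one of the $\beta_i$, so $k_0\leq k_1<n$.
Furthermore $m(f)=a+1$ and
\begin{equation}\label{3.1}
\inn(f)=\sum_{i:\,\beta_i=e}x_iF_i(y)+G(x_{k_1+1},\dots,x_n),
\end{equation}
and a general linear combination of the $F_i$ is nondegenerate. The
part of $f$ of degree $a$ in $y$ depends only on $y$ and
$c=(x_1,\dots,x_{k_1})$. We call it $F_c(y)$. It is nondegenerate for
general $c$.
\end{lemma}

{\bf Proof:}
The restriction of $\paa_if$ to the $y$-space vanishes unless
$D-\beta_i$ is a multiple of $\beta_n$. This means $\beta_i=\beta_n$ if
$e=0$, and $\beta_i=e$ if $e>0$. The restrictions have no common zero
except $0$. Together with \eqref{2.1} this gives (a).

Suppose $e>0$. Then each monomial of $f$ has degree at least $a+1$. If
one of degree $a+1$ contains a variable with $\beta_i\leq e$, then
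$\beta_i=e$, and its other $a$ factors belong to $y$. This gives
\eqref{3.1}. The $F_i$ are the restrictions above, so Bertini's theorem
applies to them. Finally, $F_c-\sum_{\beta_i=e}c_iF_i$ does not depend
on the $c_i$ with $\beta_i=e$. So $F_c$ is nondegenerate if these $c_i$
are general and large. \hfill$\Box$

\begin{lemma}\label{t3.2}
Let $Q$ be a polynomial.

\medskip
(a) If $Q\sim F$ for a nondegenerate form $F$ of degree $a$, then
$m(Q)=a$.

\medskip
(b) If $e>0$ and $Q\sim\inn(f)$, then $m(Q)\geq a+1$.
\end{lemma}

{\bf Proof:}
By Lemma \ref{t2.4} we can suppose that $Q$ is homogeneous and that the
homeomorphism $\psi$ and the logarithm are defined globally.

(a) We argue as in \cite{FS16}. The fiber $Q^{-1}(1)$ is homotopy
equivalent to the pullback under $Q$ of the universal covering of
$\C^*$, and the monodromy corresponds to the deck transformation. So
the powers of the monodromies of $Q$ and $F$ have the same Lefschetz
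numbers. The monodromy of $Q$ generates a free action of a cyclic group
of order $\deg Q$. Therefore its $j$-th power has Lefschetz number
$\chi(Q^{-1}(1))$ if $\deg Q$ divides $j$, and $0$ otherwise. The same
holds for $F$. This shows $\deg Q=a$ if
$\chi(F^{-1}(1))=1-(1-a)^l$ is not $0$.

In the remaining case $a=2$ and $l$ is even. Then $F$ is reduced. So is
$Q$, as one sees from the winding numbers along meridians. Ambient
bi-Lipschitz homeomorphisms of reduced hypersurfaces preserve
multiplicity two \cite[Corollary 3.5]{FJS25}. So again $\deg Q=a$.

(b) Let $\psi$ map $V(\inn(f))$ to $V(Q)$. Choose a point $p$ with
$p_i=0$ for $\beta_i\neq e$ such that $F:=\sum_{\beta_i=e}p_iF_i$ is
nondegenerate. By \eqref{3.1}, $F$ is the initial form of $\inn(f)$ at
$p$. By Lemma \ref{t2.4} and part (a), the initial form $Q'$ of $Q$ at
$\psi(p)$ satisfies $Q'\sim F$ and has degree $a$. If $\deg Q\leq a$,
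then $Q'=Q$ and $\inn(f)\sim Q\sim F$. This contradicts part (a), as
$m(f)=a+1$. \hfill$\Box$

\medskip
As $\inn(g)\sim\inn(f)$, we obtain $m(g)\geq m(f)$, and Theorem
\ref{t1.3} is proved in the case $e=0$. {\it From now on we suppose
$e>0$.}

\begin{lemma}\label{t3.3}
Let $c\in\C^{k_1}$, let $K\subset\{c\}\times\C^{n-k_1}$ be compact, and
let $x\in r*K$. Let $r\to0$ and $0<\rho\leq r$. The following limits
are uniform in $x$ and locally uniform in $z$.

\medskip
(a) If $r^e=o(\rho)$, then $\rho^{-a-1}f(x+\rho z)$ tends to $\inn(f)$.

\medskip
(b) If $r^{\beta_n}=o(\rho)$ and $\rho=o(r^e)$, then
$r^{-e}\rho^{-a}f(x+\rho z)$ tends to $F_c$.
\end{lemma}

{\bf Proof:}
We have $x_i+\rho z_i=O(\max(r^{\beta_i},\rho))$. Consider a monomial
of $f$, and let $q$ be the number of its factors with
$r^{\beta_i}\leq\rho$.

If $q\geq a+1$, the monomial is $O(\rho^{a+1})$, and it is
$o(\rho^{a+1})$ unless its degree is $a+1$. If $q\leq a$, the other
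factors have total weight at least $D-q\beta_n$. So the monomial is
$$O(\rho^qr^{D-q\beta_n})
=O\bigl(r^e\rho^a(r^{\beta_n}/\rho)^{a-q}\bigr).$$
It is $o(r^e\rho^a)$ unless $q=a$ and all $a$ factors belong to $y$.

Thus in (a) only the monomials of $\inn(f)$ survive. Their variables
satisfy $\beta_i\geq e$, so $x_i=o(\rho)$. In (b) only the monomials of
degree $a$ in $y$ survive. Here $x_i=o(\rho)$ for $\beta_i=\beta_n$,
and $x_i+\rho z_i=r^{\beta_i}(c_i+o(1))$ for $i\leq k_1$. \hfill$\Box$

\begin{proposition}\label{t3.4}
Let $c$ and $K$ be as in Lemma \ref{t3.3}, with $F_c$ nondegenerate.
Let $\theta<D+m(g)-m(f)$. Then for all small $r>0$
$$|g\circ\varphi|<r^\theta\qquad\textup{on }r*K.$$
\end{proposition}

{\bf Proof:}
For $x\in r*K$ let $\sigma(\rho)$ be the maximum of $|g|$ on the ball
of radius $\rho$ around $\varphi(x)$. Then $\sigma(r)=O(r^{m(g)})$. Fix
a small $\eps>0$. We claim that for small $r$ and all $x\in r*K$
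\begin{align}
\sigma(\rho/2)&\leq2^{-a-1+\eps}\sigma(\rho)
&&\textup{if }r^{e-\eps}\leq\rho\leq r,\label{3.2}\\
\sigma(\rho/2)&\leq2^{-a+\eps}\sigma(\rho)
&&\textup{if }r^{\beta_n-\eps}\leq\rho\leq r^{e+\eps}.\label{3.3}
\end{align}
If not, apply Lemma \ref{t2.4} to a sequence of counterexamples with
$r\to0$. By the Lemmas \ref{t3.3} and \ref{t3.2}, the limit $Q_\infty$
of $g$ has multiplicity at least $a+1$ in the case \eqref{3.2} and $a$
in the case \eqref{3.3}. The Schwarz lemma for $Q_\infty$ gives a
contradiction.

Now halve $\rho$ repeatedly, starting with $\rho=r$. This yields
$|g(\varphi(x))|\leq r^{\theta'-O(\eps)}$ with
$$\theta'=m(g)+(a+1)(e-1)+a(\beta_n-e)=D+m(g)-(a+1).\eqno\Box$$

\section{Slopes of twisted monodromies}\label{c4}

\noindent
The calculation in this section is of the kind introduced by A'Campo
\cite{AC75} and extended to Alexander modules by Sabbah \cite{Sab90}.

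\begin{notations}\label{t4.1}
Fix a transcendental real number $\lambda>1$. For a continuous function
$h$ without zeros, $\LL_h$ is the pullback under $h$ of the complex
local system of rank one on $\C^*$ with monodromy $\lambda$. By Lemma
\ref{t2.3}, we can identify $\varphi^*\LL_g$ with $\LL_f$.

A complex number of absolute value $\lambda^p$ has {\it slope} $p$. The
slopes of a linear automorphism are those of its eigenvalues. Its
{\it slope $p$ part} is the sum of the generalized eigenspaces of slope
$p$.
\end{notations}

Let $Z$ be a complex manifold with a simple normal crossing divisor
$E=\bigcup_vE_v$. Let $E_v^\circ$ be the set of points which lie on
$E_v$ and on no other component. Let $\tau$ be a holomorphic and $h$ a
meromorphic function, both invertible on $Z-E$, with orders $m_v$ and
$N_v$ along $E_v$. Let $C\subset\tau^{-1}(0)$ be a compact analytic
set. For small $t\neq0$, let $Z_t$ be the part of $\tau^{-1}(t)-E$ in a
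small regular neighborhood of $C$. Moving $t$ around $0$ gives a
monodromy on $H^*(Z_t,\LL_h)$.

\begin{lemma}\label{t4.2}
(a) Each slope of this monodromy is a quotient $N_v/m_v$ with $m_v>0$
and $E_v\cap C\neq\emptyset$. The slope $p$ part has the Euler
characteristic
\begin{equation}\label{4.1}
\sum_{v:\,N_v=pm_v}m_v\,\chi(E_v^\circ\cap C).
\end{equation}
The same holds for $H_*(Z_t,\LL_h)$.

\medskip
(b) For small rational $\eps>0$ and $|t|\ll1$, the number \eqref{4.1}
is also the Euler characteristic of
$Z_t\cap\{|t|^{p+\eps}\leq|h|\leq|t|^{p-\eps}\}$.
\end{lemma}

{\bf Proof:}
The cohomology is the hypercohomology on $C$ of the complex of nearby
cycles. So eigenvalues and Euler characteristics can be determined on
the stalks. At a point of $C$, let $I$ be the set of components through
it. The local piece of $Z_t$ is homotopy equivalent to
$$\Bigl\{z\in(S^1)^I\ \Big|\ \prod_{v\in I}z_v^{m_v}=1\Bigr\}.$$

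Suppose that $(N_v)_{v\in I}$ is not proportional to $(m_v)_{v\in I}$.
Then $\tau$ and $h$ are monomials in suitable coordinates. A circle
acts on the local piece, preserves $|h|$, and rotates $h$ with nonzero
degree. So the twisted cohomology of the piece vanishes, and the part
of the piece which is considered in (b) has Euler characteristic $0$.

Suppose $(N_v)_{v\in I}=p'\cdot(m_v)_{v\in I}$. Then $\LL_h$ is trivial
on the piece, and the monodromy has the single slope $p'$. The Euler
characteristic is $m_v$ if $I=\{v\}$, and $0$ if $|I|\geq2$. Here $|h|$
is comparable to $|t|^{p'}$. So the set in (b) contains the piece if
$p'=p$ and misses it otherwise.

Summing over the strata of $C$ gives both formulas. The statement for
homology follows by duality. \hfill$\Box$

\section{A lower bound for the gradient of $g$}\label{c5}

\noindent
In this section $f$ is any polynomial with $f(0)=0$ and an isolated
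critical point at $0$. Its \L ojasiewicz exponent $L(f)\geq1$ is the
smallest $L$ with $|\nabla f(x)|\geq\textup{const}\cdot|x|^L$ near $0$.
Its invariance under bi-Lipschitz equivalences of the {\it functions}
is \cite[Theorem 6.1]{BF14}. We need a comparison in which only the
zero sets correspond.

\begin{proposition}\label{t5.1}
If $f\sim g$, then $L(g)\leq L(f)$.
\end{proposition}

The proof is prepared by a definition and two lemmas. For a bounded
open semialgebraic set $U\subset\C^n-\{0\}$, the groups
$H^i(rU-V(f),\LL_f)$ for small $r>0$ are canonically identified, by
Hardt's theorem. They form a presheaf on a basis of the topology. Its
sheaf $\HH^i_f$ is the $i$-th cohomology sheaf of the specialization at
$0$ of the derived direct image of $\LL_f$. It is constructible with
respect to a $\C^*$-invariant algebraic stratification
\cite[Sections 4.2 and 8.6]{KS90}. The loop $s\mapsto\exp(2\pi is)z$
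defines a monodromy on the stalk at $z$.

\begin{definition}\label{t5.2}
$A_f(p)$ is the integral over $\PP^{n-1}$, with respect to the Euler
characteristic, of the function
$$[z]\mapsto\sum_i(-1)^i\dim
(\textup{slope $p$ part of }\HH^i_{f,z}).$$
\end{definition}

Choose a log resolution $Z\to(\C^n,0)$ of the product of $f$, the
maximal ideal and the Jacobian ideal $\Jac(f)$, which is an isomorphism
outside $0$. Let $N_v$, $m_v$ and $j_v$ be the respective orders along
the exceptional divisors $E_v$. The resolution factors through the blow
up of $0$. Apply Lemma \ref{t4.2} to the fiber $C$ over
$[z]\in\PP^{n-1}$, to $h=f$, and to a linear form $\tau$ with
$\tau(z)\neq0$. It shows that all slopes on the stalks are positive and
that
\begin{equation}\label{5.1}
A_f(p)=\sum_{v:\,N_v=pm_v}m_v\,\chi(E_v^\circ).
\end{equation}

\begin{lemma}\label{t5.3}
If $f\sim g$, then $A_f=A_g$.
\end{lemma}

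{\bf Proof:}
Let $\varphi$ give $f\sim g$, and let $\psi$ be the limit of the maps
$\varphi(r_\nu z)/r_\nu$ for some sequence $r_\nu\to0$. If
$\psi(\overline U)\subset U'$, then $\varphi(r_\nu U)\subset r_\nu U'$
for large $\nu$. Take the ultraproduct of the induced maps in
cohomology, for a nonprincipal ultrafilter on $\N$. Do the same for
$\varphi^{-1}$. This gives mutually inverse morphisms between
$\psi^*\HH^i_g$ and $\HH^i_f$, after extension of scalars to the
ultrapower of $\C$.

Put $\HH_f:=\bigoplus_i\HH^i_f$ and $Y_0:=\C^n-\{0\}$. Let $Y_{j+1}$ be
the set of points in $Y_j$ near which $\HH_f|_{Y_j}$ is not locally
constant. The $Y_j$ are algebraic cones of decreasing dimensions. We
call the components of the differences $Y_j-Y_{j+1}$ strata. Then
$\psi$ maps each stratum $S$ for $f$ onto a stratum $S'$ for $g$. The
local systems $\psi^*\HH^i_g$ and $\HH^i_f$ on $S$ are isomorphic over
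an extension field, and therefore over $\C$.

Suppose $\HH_f|_S\neq0$. Let $\gamma\in\pi_1(S)$ be the class of a
circle orbit, and let $\gamma'$ be the preimage of the class of a
circle orbit in $S'$. Both are central. So $\HH_f|_S$ is a direct sum
of local systems $V$ on which both have a single eigenvalue. The class
$\log|\det V|\in H^1(S,\R)$ is positive on $\gamma$ and on $\gamma'$.
Therefore the classes $u\in H^1(S,\Z)$ with $u(\gamma),u(\gamma')>0$
span $H^1(S,\Q)$.

Such a class $u$ defines an infinite cyclic covering of $S$. This
covering space is homotopy equivalent to a cyclic covering of degree
$u(\gamma)$ of $S/\C^*$. So the $j$-th power of the deck transformation
has Lefschetz number $u(\gamma)\chi(S/\C^*)$ if $u(\gamma)$ divides
$j$, and $0$ otherwise. The same holds with $\gamma'$ and $S'$.

Hence either $\chi(S/\C^*)=\chi(S'/\C^*)=0$, or these two numbers are
equal and $\gamma=\gamma'$ in $H_1(S,\Q)$. In the second case $\gamma$
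and $\gamma'$ have the same slope on each $V$. In both cases $S$ and
$S'$ contribute equally to $A_f(p)$ and $A_g(p)$. \hfill$\Box$

\begin{lemma}\label{t5.4}
$A_f(p)=0$ for $p>L(f)+1$. If $L(f)>1$, then $A_f(L(f)+1)\neq0$.
\end{lemma}

{\bf Proof:}
Choose a general flag $0=H^0\subset\dots\subset H^n=\C^n$. For
$0\leq k<n$ let $\ell_k$ be a linear form on $H^{k+1}$ with kernel
$H^k$. Let $J_k(p)$ be the sum of the multiplicities of those branches
of the polar curve of $(f|_{H^{k+1}},\ell_k)$ on which $|f|$ is
comparable to $|x|^p$. For $k=0$ the polar curve is $H^1$. We use three
results of Teissier.
\begin{itemize}
\item[(i)] The polar curve is transversal to $H^k$ \cite{Te77}.
\item[(ii)] $L(f)+1$ is the largest $p$ with $J_{n-1}(p)>0$
\cite{Te77}.
\item[(iii)] $\Jac(f|_{H^{k+1}})$ and $\Jac(f)\OO_{H^{k+1}}$ have the
same integral closure \cite{Te73}.
\end{itemize}

Consider $f$ on the local slice $\{\ell_k=t\}$. By (i), it has $J_k(p)$
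critical points with $|t|^{p+\eps}\leq|f|\leq|t|^{p-\eps}$, counted
with their Milnor numbers. Away from their values it is a fibration
over this annulus. So the preimage of the annulus has Euler
characteristic $(-1)^kJ_k(p)$. The strict transforms $\www H^k\subset Z$
are transversal to the divisor. Lemma \ref{t4.2} (b) gives
$$\sum_{v:\,N_v=pm_v}m_v\,
\chi\bigl(E_v^\circ\cap(\www H^{k+1}-\www H^k)\bigr)=(-1)^kJ_k(p).$$
With \eqref{5.1} we obtain
\begin{equation}\label{5.2}
A_f(p)=\sum_{k=0}^{n-1}(-1)^kJ_k(p).
\end{equation}

The divisors $\eta:=-\sum m_vE_v$ and $\xi:=-\sum j_vE_v$ are base
point free. The polar curve in $H^{k+1}$ is defined by $k$ general
linear combinations of partial derivatives. On a branch whose strict
transform meets $E_v$, the form $\ell_k$ has order $m_v$, the gradient
has order $j_v$, and so $f$ has order $j_v+m_v$. With (iii) this shows
$$J_k(p)=\sum_{v:\,j_v=(p-1)m_v}m_v\,
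(\eta^{n-1-k}\cdot\xi^k\cdot E_v).$$

Write $L:=L(f)$. Then $j_v\leq Lm_v$ for all $v$. This proves the first
claim. The divisor $\xi-L\eta=\sum(Lm_v-j_v)E_v$ is effective and
contains no $E_v$ with $j_v=Lm_v$. As $\eta$ and $\xi$ are nef,
$$J_k(L+1)\geq L\cdot J_{k-1}(L+1)\geq0
\qquad\textup{for }1\leq k<n.$$
If $L>1$, this and (ii) show that the alternating sum \eqref{5.2} does
not vanish at $p=L+1$. \hfill$\Box$

\medskip
{\bf Proof of Proposition \ref{t5.1}:}
If $L(g)>L(f)$, then $A_g(L(g)+1)\neq0$ and $A_f(L(g)+1)=0$ by Lemma
\ref{t5.4}. This contradicts Lemma \ref{t5.3}. \hfill$\Box$

\medskip
For the quasihomogeneous $f$ of the Notations \ref{t2.1}, the estimate
\eqref{2.2} gives $L(f)\leq D-1$. Therefore
\begin{equation}\label{5.3}
|\nabla g(x)|\geq\textup{const}\cdot|x|^{D-1}\qquad\textup{near }0.
\end{equation}

\section{General fibers of coordinate projections}\label{c6}

\noindent
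This section concerns only $f$. Let $1\leq k\leq k_1$, so that
$\beta_k<\beta_n$. For $c\in\C^k$ let $f_c$ be the polynomial
$f(c,\cdot)$ on $\C^{n-k}$. For $S\subset\C^k$ put
$$M(S):=(S\times\C^{n-k})-X.$$
From now on, homology groups of subsets of $\C^n-X$ have coefficients
in $\LL_f$.

\begin{lemma}\label{t6.1}
For all $c$ in an open dense semialgebraic subset of $\C^k$, the
gradient map $\nabla f_c:\C^{n-k}\to\C^{n-k}$ is proper.
\end{lemma}

{\bf Proof:}
The set of $c$ where it is not proper is semialgebraic. Suppose that it
has an interior point. Semialgebraic choice then gives an open set
$U\subset\C^k$ and a semialgebraic family of points
$x(c,s)=(c,u(c,s))$, for $c\in U$ and large real $s$, such that
$\|x(c,s)\|=s$ and such that the $\paa_jf(x(c,s))$ with $j>k$ are
bounded.

The functions $s^{-\beta_j}u_j$ are bounded. By the Puiseux theorem
with parameters \cite{Pa84}, after shrinking $U$ they are real analytic
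in $(c,s^{-1/q})$ near $s=\infty$, for some $q\in\N$. So $s\,\paa_su_j$
and $\paa u_j/\paa c_i$ are $O(s^{\beta_j})$.

The function $\Phi:=f(x(c,s))$ is a convergent Laurent series in
$s^{-1/q}$ with real analytic coefficients. The chain rule gives
$s\,\paa_s\Phi=O(s^{\beta_n})$. So no exponent of $s$ in $\Phi$ exceeds
$\beta_n$, and $\paa\Phi/\paa c_i=O(s^{\beta_n})$. For $i\leq k$ we
obtain
$$\paa_if(x(c,s))=\frac{\paa\Phi}{\paa c_i}
-\sum_{j>k}\paa_jf\cdot\frac{\paa u_j}{\paa c_i}=O(s^{\beta_n}).$$
Thus the left hand side of \eqref{2.2} is $O(s^{\beta_k+\beta_n})$.
This is impossible, as $\beta_k+\beta_n<D$. \hfill$\Box$

\medskip
Let $G_k\subset\C^k-\{0\}$ be a dense Zariski open set over which
$M(G_k)\to G_k$ is a locally trivial fibration \cite{Ve76} and $0$ is a
regular value of $f_c$. A point $c\in G_k$ with $\nabla f_c$ proper is
called {\it good}.

\begin{lemma}\label{t6.2}
For good $c$, $H_i(M(c))\neq0$ if and only if $i=n-k$.
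\end{lemma}

{\bf Proof:}
The proper map $\nabla f_c$ is finite and surjective. So the sum
$\delta$ of the Milnor numbers of $f_c$ is finite and positive.
Furthermore $f_c$ is tame in the sense of Broughton. By \cite{Br88}, it
is a locally trivial fibration over its regular values, and each
critical point contributes as many cells of dimension $n-k$ as its
Milnor number says. So, up to homotopy, $M(c)$ arises from
$V(f_c)\times S^1$ by attaching $\delta$ such cells. The twisted
homology of $V(f_c)\times S^1$ vanishes. \hfill$\Box$

\medskip
Now let $2\leq k\leq k_1$. Let $c\in\C^{k-1}$ be good and such that
$(c,t)$ is good for a dense set of $t\in\C$. Identify the line
$\{c\}\times\C$ with $\C$. Then $\Sigma:=\C-G_k$ is finite, and the
groups $H_{n-k}(M(c,t))$ form a local system $\HH$ on $\C-\Sigma$. By
Lemma \ref{t6.2},
$$H_{n-k+1}(M(\C-\Sigma))=H_1(\C-\Sigma,\HH).$$

\begin{proposition}\label{t6.3}
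For each direct summand $V\neq0$ of the local system $\HH$, the map
$$H_1(\C-\Sigma,V)\to H_{n-k+1}(M(c))$$
is not zero.
\end{proposition}

{\bf Proof:}
First we bound the slopes of the local monodromies of $\HH$. Near
$t_0\in\Sigma$, each critical value $b(t)$ of $f_{(c,t)}$ has a size
comparable to $|t-t_0|^p$ for some $p\in\Q$. Apply Lemma \ref{t4.2} to
a suitable compactification of $M(c)$, with $\tau=t-t_0$, $h=f$ and
$C=\tau^{-1}(0)$. For good $(c,t)$, the set in its part (b) has, up to
sign, the number of critical points with exponent $p$ as its Euler
characteristic. The homology is concentrated in one degree. So the
slopes of the monodromy $T_{t_0}$ are the exponents $p$. In the same
way, the slopes along a large positively oriented circle are the
exponents $p$ for which some $|b(t)|$ is comparable to $|t|^p$ as
$t\to\infty$.

Along the corresponding branch of critical points,
$$\nabla f_c=(b'(t),0,\dots,0).$$
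For $t\to\infty$ the branch is unbounded. So $b'(t)\to\infty$, and
$p>1$. At $t_0$, an exponent $p>1$ would give $b\to0$ and $b'\to0$. As
$\nabla f_c$ is proper, the branch would converge to a critical point
of $f_c$ with value $0$. There is none. So $p\leq1$ at $t_0$.

The determinant of the monodromy of $V$ along the large circle is the
product of the local determinants. The invariants $V^{T_{t_0}}$ have
slope $0$. Hence
$$\rk V<\sum_{t_0\in\Sigma}\bigl(\rk V-\dim V^{T_{t_0}}\bigr),$$
and therefore
\begin{equation}\label{6.1}
\dim H_1(\C-\Sigma,V)\geq(|\Sigma|-1)\rk V
>\sum_{t_0\in\Sigma}\dim V^{T_{t_0}}.
\end{equation}

Cover $\C$ by $\C-\Sigma$ and small discs around the points of
$\Sigma$. By the Mayer-Vietoris sequence, the kernel of
$H_1(\C-\Sigma,\HH)\to H_{n-k+1}(M(c))$ lies in the image of the first
homology $\bigoplus_{t_0}\HH^{T_{t_0}}$ of the punctured discs. As $V$
is a direct summand, this image meets $H_1(\C-\Sigma,V)$ in the image
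of $\bigoplus_{t_0}V^{T_{t_0}}$. Now \eqref{6.1} finishes the proof.
\hfill$\Box$

\section{When does twisted homology split along a level of $|g|$?}
\label{c7}

\noindent
For $t>0$, a compact set $O$ near $0$ is called {\it $t$-split} if
$\varphi(O)$ is a domain with smooth boundary, and if all fibers
$g^{-1}(b)$ with $|b|=t$ are smooth in $\varphi(O)$ and transversal to
its boundary.

In that case $\varphi(O)\cap\{|g|=t\}$ is a bundle of compact manifolds
over the circle. As $\lambda$ is transcendental, the Wang sequence
shows that its twisted homology vanishes. The Mayer-Vietoris sequence
gives
\begin{equation}\label{7.1}
H_*(O-X)=H_*(O\cap\{0<|g\circ\varphi|\leq t\})\oplus
H_*(O\cap\{|g\circ\varphi|\geq t\}).
\end{equation}
We call the first summand the {\it small part}. The same decomposition
holds for pairs $O'\subset O$ of $t$-split sets. It is compatible with
the maps induced by inclusions and with boundary maps. The next lemma
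provides enough $t$-split sets.

\begin{lemma}\label{t7.1}
Consider $\beta\geq1$ and sequences $r_\nu\to0$ in $\R_{>0}$ and
$x_\nu\to0$ in $\C^n$. For a subsequence and for all but finitely many
$\theta>0$ the following holds. If $A\subset A'\subset\C^n$ with $A$
compact and $A'$ open, then for large $\nu$ there is an
$r_\nu^\theta$-split set $O$ with
$$x_\nu+r_\nu^\beta A\ \subset\ O\ \subset\ x_\nu+r_\nu^\beta A'.$$
\end{lemma}

{\bf Proof:}
Let $\psi$ be a limit of the rescalings of $\varphi$ as in Lemma
\ref{t2.4}, with $\rho_\nu=r_\nu^\beta$. Put
$g_\nu(z):=g(\varphi(x_\nu)+r_\nu^\beta z)$. Let
$\Gamma_\nu\subset\PP^n\times\PP^{n-1}\times\PP^1$ be the closure of
the set of points $(z,[dg_\nu(z)],g_\nu(z))$. Its fibers over $b\in\C$
are cycles of dimension $n-1$. Their Chow forms in the Segre embedding
are given by a polynomial $\sum_jC_{\nu,j}b^j$ whose coefficients are
forms.

All $\Gamma_\nu$ arise from one variety by affine changes of $z$. The
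entries of these changes and of their inverses are $O(r_\nu^{-\beta})$.
So the finite set of $j$ with $C_{\nu,j}\neq0$ is independent of $\nu$.
For a subsequence, $C_{\nu,j}/|C_{\nu,j}|$ and
$\log|C_{\nu,j}|/\log r_\nu$ converge for all these $j$. Let $\alpha_j$
be the second limit. For all but finitely many $\theta$, the numbers
$\alpha_j+j\theta$ are pairwise different. Then one term dominates on
the circle $|b|=r_\nu^\theta$. So the fibers over this circle converge
uniformly to a single cycle. Let $\Lambda$ be its support. It has real
dimension $2n-2$.

Choose a compact domain $\Omega\subset\psi(A')$ with smooth boundary
which contains $\psi(A)$ in its interior. The points of $\paa\Omega$
with their complex tangent hyperplanes form a compact manifold of real
dimension $2n-1$ in $\C^n\times\PP^{n-1}$. The affine group acts
transitively on this space, which has real dimension $4n-2$. After a
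small general affine change of $\Omega$, this manifold is disjoint from
$\Lambda$. Then for large $\nu$ all fibers $g_\nu^{-1}(b)$ with
$|b|=r_\nu^\theta$ are transversal to $\paa\Omega$. They are smooth in
$\Omega$, as $g$ has an isolated critical point. Take
$O:=\varphi^{-1}(\varphi(x_\nu)+r_\nu^\beta\Omega)$. \hfill$\Box$

\section{Proof of Theorem \ref{t1.3}}\label{c8}

\noindent
By section \ref{c3}, it remains to exclude the case
\begin{equation}\label{8.1}
e>0\qquad\textup{and}\qquad m(g)\geq m(f)+1.
\end{equation}
We suppose \eqref{8.1}. Choose $c\in\C^{k_1}$, and write
$c^{(k)}:=(c_1,\dots,c_k)$. By the Lemmas \ref{t3.1} and \ref{t6.1}, we
can arrange that $F_c$ is nondegenerate, that all $c^{(k)}$ are good,
and that the good points are dense in each line
$\{c^{(k-1)}\}\times\C$.

For $k_0<k\leq k_1$ let $B_k$ be a finite piecewise linear graph with
vertex $c^{(k)}$ which is a deformation retract of
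$(\{c^{(k-1)}\}\times\C)\cap G_k$. Let $B_{k_0}$ be the point
$c^{(k_0)}$. Let $\MM$ be the finite family of the sets $M(S)$, where
$S$ is a nonempty subcomplex of some $B_k$ with $k_0\leq k\leq k_1$. It
is partially ordered by inclusion. Note
$$M(c^{(k)})\subset M(B_k)\subset M(c^{(k-1)})
\qquad\textup{for }k_0<k\leq k_1.$$

\begin{lemma}\label{t8.1}
There are endomorphisms $\Theta$ of all groups $H_*(M)$ and $H_*(M,M')$
with $M'\subset M$ in $\MM$ which have the following properties.

\medskip
(a) They commute with the maps induced by inclusions and with boundary
maps.

\medskip
(b) $\Theta$ is the identity on $H_*(M(c^{(k_1)}))$.

\medskip
(c) $\Theta$ is zero on $H_*(M(c^{(k_0)}))$.
\end{lemma}

{\bf Proof:}
For $M=M(S)\in\MM$ with $S\subset B_k$, choose a compact set
$K_M\subset M$ and an open neighborhood $U$ of $S$ in $G_k$ such that
the inclusions
$$K_M\subset M\subset M^+:=M(U)$$
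are homotopy equivalences. We choose the $K_M$ in increasing order of
$M$ and the $M^+$ in decreasing order, so that both depend
monotonically on $M$.

For $r>0$ let $x_M(r)$ be the point with the coordinates
$r^{\beta_i}c_i$ for $\beta_i<\beta_k$ and $0$ otherwise. As $r\to0$,
the sets $r^{-\beta_k}(r*K_M-x_M(r))$ converge to the projection $A_M$
of $K_M$ to the space of the variables with $\beta_i=\beta_k$. Let
$A_M(\eps)$ be its open $\eps$-neighborhood. A displacement by
$\eps r^{\beta_k}$ changes each of the first $k$ coordinates of
$r^{-1}*x$ by at most $\eps$. So there is an $\eps_0>0$ such that for
all $M$ and small $r$
\begin{equation}\label{8.2}
\bigl(x_M(r)+r^{\beta_k}A_M(2\eps_0)\bigr)-X\ \subset\ r*M^+.
\end{equation}

Choose numbers $0<\eps_M<\eps_0/3$ with $3\eps_{M'}<\eps_M$ for
$M'\subsetneq M$. Start with any sequence $r_\nu\to0$, and apply Lemma
\ref{t7.1} once for each $M$. We obtain a subsequence, a number
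$\theta\in(D,D+1)$ and, for $r=r_\nu$ small, $r^\theta$-split sets
$O_M$ with
$$x_M(r)+r^{\beta_k}A_M(\eps_M)\ \subset\ O_M\ \subset\
x_M(r)+r^{\beta_k}A_M(2\eps_M).$$
For small $r$ we have
$$r*K_M\ \subset\ O_M-X\ \subset\ r*M^+.$$
Also $O_{M'}\subset O_M$ for $M'\subsetneq M$. Indeed, the index $k'$
of $M'$ is at least $k$. So $O_{M'}$ lies within distance
$3\eps_{M'}r^{\beta_k}$ of $r*K_{M'}$, and $K_{M'}\subset K_M$.

The map $x\mapsto r*x$ preserves $\LL_f$. We define $\Theta$ as the
composition
$$H_*(M)\cong H_*(r*K_M)\to H_*(O_M-X)\to H_*(O_M-X)
\to H_*(r*M^+)\cong H_*(M),$$
where the middle arrow is the projection to the small part in
\eqref{7.1}. For pairs the definition is the same. Then (a) holds.

(b) Let $M=M(c^{(k_1)})$. By \eqref{8.1} and $\theta<D+1$, Proposition
\ref{t3.4} gives $|g\circ\varphi|<r^\theta$ on $r*K_M$ for small $r$.
So $H_*(r*K_M)$ maps into the small part.

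(c) Let $M=M(c^{(k_0)})$. Here $\beta_k=1$, and $|x|$ is comparable to
$r$ on $O_M$ if $\eps_0$ is small. Integrate the vector field
$\overline{\nabla g}/|\nabla g|^2$ over the radial segments of the disc
$\Delta:=\{|b|\leq r^\theta\}$. By \eqref{5.3}, the trajectories
through the points of $\varphi(O_M)\cap g^{-1}(\Delta)$ have length
$$O(r^{\theta-D+1})=o(r).$$
Let $Y\subset V(g)$ be the compact set of their end points over $b=0$.
The trajectories which start in $Y$ obey the same estimate. They form a
set $W$ which is homeomorphic over $\Delta$ to $Y\times\Delta$. It
contains $\varphi(O_M)\cap g^{-1}(\Delta)$ and lies within distance
$o(r)$ of $\varphi(O_M)$. As $\varphi^{-1}$ is Lipschitz, \eqref{8.2}
gives
$$O_M\cap\{0<|g\circ\varphi|\leq r^\theta\}\ \subset\
\varphi^{-1}(W)-X\ \subset\ r*M^+.$$
The set in the middle is homeomorphic to $Y\times(\Delta-\{0\})$, and
its twisted homology vanishes. So the small part maps to $0$.
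\hfill$\Box$

\medskip
{\bf Claim:} {\it For $k_0\leq k\leq k_1$, the endomorphism $\Theta$ of
$H_{n-k}(M(c^{(k)}))$ is not nilpotent.}

\medskip
{\bf Proof of the Claim:}
For $k=k_1$ this follows from Lemma \ref{t8.1} (b) and Lemma
\ref{t6.2}. Suppose that it holds for some $k>k_0$. Let $\HH$ be the
local system on $B_k$ from section \ref{c6}.

The inclusion of a vertex into an edge of $B_k$ induces an isomorphism
of the homology groups of the corresponding members of $\MM$. By Lemma
\ref{t8.1} (a), $\Theta$ defines an endomorphism of the local system
$\HH$. The map which it induces on
$$H_1(B_k,\HH)=H_{n-k+1}(M(B_k))$$
is again $\Theta$. This holds because this group embeds into the direct
sum of the groups $H_{n-k+1}(M(I),M(\paa I))$ over the edges $I$, and
each summand embeds into $H_{n-k}(M(\paa I))$ by the boundary map.

The Fitting decomposition gives a direct summand $V\neq0$ of $\HH$ on
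which $\Theta$ is invertible. By Proposition \ref{t6.3}, the image of
$H_1(B_k,V)$ in $H_{n-k+1}(M(c^{(k-1)}))$ is not zero. $\Theta$ maps
this image onto itself. This proves the Claim for $k-1$.
\hfill($\Box$)

\medskip
For $k=k_0$ the Claim contradicts Lemma \ref{t8.1} (c). So \eqref{8.1}
is impossible, and Theorem \ref{t1.3} is proved. \hfill$\Box$

\section{Earlier cases and remaining cases}\label{c9}

\begin{example}\label{t9.1}
For integers $2\leq a<b<d$ consider the sum of two chain type
singularities
$$f=x_1^d+x_1u_1^b+u_1y_1^a+x_2^d+x_2u_2^b+u_2y_2^a.$$
Its multiplicity is $a+1\geq3$. Its initial form $u_1y_1^a+u_2y_2^a$ is
irreducible, and its singular locus in $\C^6$ has dimension $4$. So
\cite{FS16}, \cite{FJS25} and \cite{Sam26} do not apply. The Milnor
fiber of the initial form carries a free $\C^*$-action. Its Euler
characteristic is $0$, and the Lefschetz numbers of its monodromy do
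not reveal the degree. By Theorem \ref{t1.3}, each reduced germ with
the ambient bi-Lipschitz type of $f$ has multiplicity $a+1$.
\end{example}

\begin{remarks}\label{t9.2}
(i) According to \cite[Theorem 1.1]{OA26-1}, there are isolated
quasihomogeneous singularities of multiplicities $2$ and $3$ with
ambiently homeomorphic zero sets. So the Lipschitz condition in Theorem
\ref{t1.3} cannot be dropped. Our proof does not depend on that result.

\medskip
(ii) All twisted homology groups above live on the complement of the
hypersurface. Therefore the proof needs $\varphi$ to be defined on the
ambient space.

\medskip
(iii) Quasihomogeneity enters in two essential ways. In Lemma
\ref{t3.3} only two limit cones occur, and their degrees differ by one.
This makes Lemma \ref{t3.2} sufficient. And Lemma \ref{t6.1} makes the
general fibers tame. For an arbitrary isolated singularity we have no
substitute for these two facts.

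\medskip
(iv) We do not know whether the germ $g$ in Theorem \ref{t1.3} must be
semiquasihomogeneous with the weights of $f$ in suitable coordinates.
\end{remarks}

\end{document}
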